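\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Oa}{\Omega}
\newcommand{\sa}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\ff}{\mathbf f}
\newcommand{\nn}{\mathbf n}
\newcommand{\sM}{\mathsf M}

\begin{document}
\title[Moving contact lines in a physical vacuum]{Local Existence and Global Stability for the Physical Vacuum Problem of Compressible Euler Equations with a Moving Contact Line}
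\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an isentropic gas bounded partly by a physical vacuum and partly by a rigid wall, so that the vacuum boundary ends on a moving contact line. For every dimension $n\ge2$, every $\gamma>1$ and every acute contact angle, we prove local existence and uniqueness of classical solutions for smooth compatible data of arbitrary size, with or without damping. With damping, we prove that every simply connected hydrostatic equilibrium with acute contact angle, in any smooth container and potential, is nonlinearly stable. Small perturbations exist for all time, and the velocity, density, vacuum boundary and contact line converge exponentially. This stability statement is shown to fail for an obtuse angle. The proof combines energy estimates for time derivatives alone with one Schauder estimate for a degenerate Lam\'e system in a wedge.
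\end{abstract}

\maketitle
\noindent{\small\textbf{MSC}: 35Q35, 35R35, 76N10, 35J70}
\tableofcontents

\section{Introduction}

Let $\cC\subset\R^n$, $n\ge2$, be a container, that is, an open set with smooth boundary. We write $d$ for the signed distance to $\pl\cC$, negative in $\cC$, and $N=\na d$. A gas which fills a bounded part $\Oa(t)$ of $\cC$ obeys
\begin{subequations}\label{euler}
\begin{align}
&\pl_t\rho+\dv(\rho u)=0 &&\text{in }\Oa(t),\\
&\pl_t(\rho u)+\dv(\rho u\otimes u)+\na p=-b\rho u-\rho\na\Phi &&\text{in }\Oa(t),\\
&\rho=0,\quad \Gamma(t)\text{ moves with the velocity }u &&\text{on }\Gamma(t)=\overline{\pl\Oa(t)\cap\cC},\\
&u\cdot N=0&&\text{on }W(t)=\pl\Oa(t)\cap\pl\cC,\\
&(\rho,u)=(\rho_0,u_0)&&\text{on }\Oa(0).
\end{align}
\end{subequations}
Here $\rho>0$ is the density, $u$ the velocity, and $p=\rho^\gamma$ with $\gamma>1$ the pressure. The constant $b\ge0$ is a friction coefficient, and $\Phi$ is a smooth potential, for instance $\Phi=gx_n$. We call $\Gamma(t)$ the vacuum boundary, $W(t)$ the wall, and $\Gamma(t)\cap W(t)$ the contact line. For $n=\gamma=2$, \eqref{euler} describes shallow water over the bottom $\Phi$, with a shoreline that runs into a sea wall.

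Let $h=\gamma(\gamma-1)^{-1}\rho^{\gamma-1}$ be the enthalpy. The vacuum is called physical if
\begin{equation}\label{physical}
0<|\na h|<\infty\quad\text{on }\Gamma(t)
\end{equation}
(cf.\ \cite{Liu}). The contact angle $\theta$, measured inside the gas, is given by $\cos\theta=N\cdot\na h/|\na h|$. The normal component of the momentum equation on the wall reads
\[
N\cdot\na h=-N\cdot\na\Phi+\na^2d(u,u).
\]
Thus the angle is acute exactly when gravity and the centrifugal force together press the gas against the wall. On a horizontal floor this is automatic. A simple example on the floor $\{x_n=0\}$ is the sliding wedge $h=-gx_n-\beta(x_1-s(t))$, $u=s'(t)e_1$, where $s''+bs'=\beta$ and $\tan\theta=\beta/g$. The hydrostatic equilibria of \eqref{euler} are
\begin{equation}\label{rest}
h=\text{const}-\Phi,\qquad u=0 .
\end{equation}

Local well-posedness under \eqref{physical} is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}; see \cite{IT,LL} for low regularity. Global solutions were first found near expanding flows, both without damping \cite{HJ,ShSi} and near Barenblatt solutions with damping \cite{LZ,Z2}. The starting point of the present paper is the work of Zeng \cite{Z1}, who obtained global solutions near a non-expanding state, namely \eqref{rest} with $\Phi=gx_n$ and $b>0$ in a horizontally periodic slab. For $n=2,3$ she proved that the velocity decays exponentially and that the density and the vacuum boundary stay close to equilibrium. In all these works the vacuum boundary never touches a wall. This excludes a gas resting in a bowl and a bounded cloud lying on the ground. To our knowledge, even local existence has been open in such situations.

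Moving contact lines have been studied for liquids. For gravity water waves, de Poyferr\'e \cite{dP} proved a priori estimates for angles smaller than $\pi/(n+1)$. With surface tension, in two dimensions, local well-posedness for acute angles was proved by Ming and Wang \cite{MW}, and recently by Huang, Li and Wang \cite{HLW} for a compressible liquid. Global stability is known for two-dimensional viscous capillary flows \cite{GT,GTW}, and global a priori estimates for the Muskat problem \cite{BCG}. In these problems the interior equations do not degenerate at the free boundary.

This paper gives an existence and stability theory for \eqref{euler}--\eqref{physical} with a contact line. We prove local existence and uniqueness for large data and all acute angles (Theorem \ref{thm-local}). For $b>0$ we prove global existence near every simply connected equilibrium with acute angles, with exponential convergence of all Eulerian quantities (Theorems \ref{thm-global} and \ref{thm-euler}). We also show that the restriction on the angle cannot be dropped (Theorem \ref{thm-obtuse}). No symmetry or irrotationality is assumed.

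The known estimates for a physical vacuum require many spatial derivatives, and their number grows as $\gamma\to1$. These derivatives are not available at a contact line. The linearized problem has singular solutions that are homogeneous of a degree $\nu(\theta)$ in the distance to the contact line, and $\nu(\theta)\to1$ as $\theta\to\pi/2$. We therefore work with a velocity that is only $C^{1,\al}$ in space but has many time derivatives. The argument has three parts.

First, we differentiate the equation in time and add a multiple of the defect in Cauchy's vorticity formula. This gives a coercive wave system, and we check afterwards that the defect vanishes. Second, we prove a Schauder estimate for the spatial part of this system, which is a Lam\'e system with a degenerate weight in a wedge. The angle enters only here, through a Liouville theorem. Third, we regard the solution as a H\"older function of space with values in a Sobolev space of time. A single interpolation inequality then links the Schauder estimate to the energy estimates for time derivatives.

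Several of these ideas have precedents. Combining time derivatives with elliptic estimates goes back at least to \cite{DH} and is used in \cite{CS,dP}. The role of the curl in the coercivity of the energy is known from \cite{JM}, and the time-differentiated equation is central in \cite{Z1,Z2}. Schauder estimates by blow-up are due to Simon \cite{Si} and were developed for degenerate weights in \cite{STV,TTV}. The corner exponents are of the kind introduced by Kondrat'ev \cite{Ko}.

{\bf Notation.} We set $\ka=\gamma-1$ and $\iota=1/\ka$. For a vector field, $(\na w)_{ij}=\pl_jw_i$ and $\curl w=\na w-(\na w)^T$. We write $A\les A'$ for $A\le CA'$, where $C$ may depend on $n,\gamma,b,\Phi$, the reference configuration and the exponent $\al$ fixed below. Integrals without a domain are taken over $\Oa$. The smooth cut-off function $\chi$ equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

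\section{The motions with acute contact angles}

We call $(\Oa,\sa)$ a \emph{configuration} if the following holds:
\begin{itemize}
\item $\sa\in C^\infty(\R^n)$, and $\Oa$ is a bounded connected component of $\cC\cap\{\sa>0\}$;
\item $\na\sa\ne0$ on $\Gamma=\pl\Oa\cap\{\sa=0\}$, and $\Gamma$ is not empty;
\item $\na\sa$ and $N$ are linearly independent on $\Gamma\cap W$, where $W=\pl\Oa\cap\pl\cC$.
\end{itemize}
Then $\Oa$ is a Lipschitz domain and $\sa$ is comparable to the distance to $\Gamma$. The configuration is \emph{acute} if $N\cdot\na\sa>0$ on $\Gamma\cap W$, and \emph{stationary} if $\sa+\Phi$ is constant. The set $W$ may be empty.

Let $x(t,\cdot):\Oa\to\Oa(t)$ be the Lagrangian flow, and put $v=x_t$, $F=\na x$ and $J=\det F$. Derivatives with respect to $x$ carry a subscript, as in $\na_xv=(\na v)F^{-1}$. Conservation of mass is expressed by $h\circ x=\sa J^{-\ka}$, and \eqref{euler} becomes
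\begin{subequations}\label{lag}
\begin{align}
&R:=v_t+bv+\na\Phi(x)+\na_x(\sa J^{-\ka})=0&&\text{in }\Oa,\label{lag-a}\\
&d(x)=0&&\text{on }W,\\
&(x,v)=(x_0,v_0)&&\text{at }t=0 .
\end{align}
\end{subequations}
By a \emph{solution} on $[0,T]$ we mean a map $x\in C^3([0,T];C^1(\bar\Oa))$ satisfying \eqref{lag}, with $\sa J^{-\ka}\in C^1$, such that each $x(t,\cdot)$ is a diffeomorphism of $\bar\Oa$ which sends $\Oa$ into $\cC$.

\subsection{Notation and main results}

For $c>0$ and $\theta\in(0,\pi)$ consider the eigenvalue problem
\begin{equation}\label{SL}
-e''-c\cot\vt\,e'=\nu(\nu+c)e\ \text{ on }(0,\theta),\qquad e\text{ regular at }0,\quad e(\theta)=0 .
\end{equation}
Its eigenfunctions $e_j$ form an orthogonal basis of $L^2(\sin^c\vt\,d\vt)$, with exponents $0<\nu_1<\nu_2<\cdots$. By the variational principle, $\nu_1(c,\theta)$ is continuous and strictly decreasing in $\theta$. Taking $e=\cos\vt$ shows that $\nu_1(c,\pi/2)=1$. We set $\nu(\theta)=\nu_1(\iota+2,\theta)$. For an acute configuration we can therefore fix $\al\in(0,1)$ with
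\begin{equation}\label{alpha}
1+\al<\nu(\theta)\quad\text{on }\Gamma\cap W .
\end{equation}
We also fix an integer $k\ge2(n+\iota)+10$ and put $K=2k-4$.

For data $x_0,v_0\in C^\infty(\bar\Oa)$, equation \eqref{lag-a} formally determines all time derivatives of $x$ at $t=0$. The data are \emph{compatible} if $\pl_t^jd(x)|_{t=0}=0$ on $W$ for $0\le j\le K+3$. These are the usual conditions at a wall. They hold, for instance, if the gas is initially at rest and in hydrostatic balance near $W$.

\begin{thm}\label{thm-local}
Let $b\ge0$, let $(\Oa,\sa)$ be an acute configuration, and let $(\mathrm{id},v_0)$ be smooth compatible data. Then there is $T>0$ such that \eqref{lag} has a unique solution on $[0,T]$. This solution belongs to $C^k([0,T];C^{1,\al}(\bar\Oa))$.
\end{thm}

Here $\sa$ is the initial enthalpy, and neither $\sa$ nor $v_0$ needs to be small.

\begin{thm}\label{thm-global}
Let $b>0$, and let $(\Oa,\sa)$ be a stationary acute configuration with $\Oa$ simply connected. There are $\bar\ve,\delta,C>0$ with the following property. If $(x_0,v_0)$ are smooth compatible data and
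\[
\ve:=\|x_0-\mathrm{id}\|_{C^{K+6}}+\|v_0\|_{C^{K+6}}\le\bar\ve,
\]
then \eqref{lag} has a unique solution on $[0,\infty)$, and
\begin{equation}\label{decay}
\|x(t)-x_\infty\|_{C^{1,\al}}+\sum_{1\le j\le k}\|\pl_t^jx(t)\|_{C^{1,\al}}\le C\ve e^{-\delta t}.
\end{equation}
The limit $x_\infty$ is a diffeomorphism of $\Oa$ onto itself with $\sa\circ x_\infty=\sa(\det\na x_\infty)^{-\ka}$.
\end{thm}

For the original problem these results take the following form.

\begin{thm}\label{thm-euler}
The flows of Theorems \ref{thm-local} and \ref{thm-global} give classical solutions of \eqref{euler}, with $u(t)\in C^{1,\al}$ and $h(t)\in C^{2,\al}$ up to the boundary. The vacuum stays physical and the contact angle stays acute. In the case of Theorem \ref{thm-global},
\[
\|u(t)\|_{C^{1,\al}(\Oa(t))}+\|h(t)-\sa\|_{C^{2,\al}(\Oa(t))}\le C\ve e^{-\delta t},
\]
and the Hausdorff distances from $\Gamma(t)$ to $\Gamma$ and from $\Gamma(t)\cap W(t)$ to $\Gamma\cap W$ are at most $C\ve e^{-\delta t}$.
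\end{thm}

The data are smoother than the solutions, and we do not identify a phase space preserved by the flow. The right angle is not covered. Neither is the periodic slab of \cite{Z1}, which is not simply connected.

\subsection{Proof of Theorems \ref{thm-local}, \ref{thm-global} and \ref{thm-euler}}

We rewrite the problem as a wave system, state two propositions about this system, and deduce the theorems from them.

\subsubsection{The wave system}
Put $d\mu=\sa^{\iota+1}dy$, $P=\sa^{\iota+1}/(\iota+1)$ and $(w,\vp)=\int\sa^\iota w\cdot\vp\,dy$. A field $w$ is \emph{tangent} if $w\cdot N=0$ on $W$. Let $V$ be the space of tangent fields with $\|w\|_V^2=\int(|w|^2+|\na w|^2)d\mu<\infty$. Its basic properties are recalled in the Appendix.

To make the constraint on the wall linear, take a cut-off function $\chi_W$ equal to $1$ near $W$ and set, for small $\eta\in\R^n$,
\[
X(y,\eta)=y+\eta+\chi_W(y)\big[d(y)+N(y)\cdot\eta-d(y+\eta)\big]N(y+\eta).
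\]
Then $X=y+\eta+O(|\eta|^2)$, and
\begin{equation}\label{chart}
d(X(y,\eta))=d(y)+N(y)\cdot\eta\quad\text{for $y$ near $W$}.
\end{equation}
We write
\[
x=X(y,\eta(t,y)),\qquad w=\eta_t,\qquad M=\pl_\eta X(y,\eta),\qquad v=Mw .
\]
By \eqref{chart}, $d(x)=0$ on $W$ if and only if $\eta$ is tangent. In that case $M\vp$ is tangent to $\pl\cC$ at $x$ if and only if $\vp$ is tangent. If a tangent field $\eta$ is small in $C^1$, then $x$ is a diffeomorphism of $\bar\Oa$. It sends $\Oa$ into $\cC$, because $|N\cdot\eta|\les\|\eta\|_{C^1}|d|$ near $W$.

Define
\[
\omega=e^{-bt}(F^TF_t-F_t^TF)|_{t=0},\qquad \Theta=\curl_xv-F^{-T}\omega F^{-1}.
\]
Since $F^T(\curl_xv)F=F^TF_t-F_t^TF$, we have $\Theta(0)=0$ and
\begin{equation}\label{cauchy}
(\pl_t+b)(F^T\Theta F)=F^T\curl_x(v_t+bv)\,F .
\end{equation}
Hence $\Theta=0$ for a solution of \eqref{lag}; this is Cauchy's formula. Instead of \eqref{lag-a} we shall solve
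\begin{equation}\label{mod}
\frac d{dt}\int\Big[\sa^\iota\big(v_t+bv+\na\Phi(x)\big)\cdot M\vp-PJ^{-\ka}\dv_x(M\vp)\Big]dy+\int PJ^{-\ka}\,\Theta:\na_x(M\vp)\,dy=0
\end{equation}
for all $\vp\in V$. If $\na_x(\sa J^{-\ka})\in L^2(\sa^\iota)$, an integration by parts in the variable $x$ shows that the first integral equals $(R,M\vp)$. So every solution of \eqref{lag} with small $\eta$ solves \eqref{mod}. The converse is proved in Section \ref{sec-curl}.

\begin{prop}\label{prop-equiv}
Let $\eta\in C^3([0,T];C^{1,\al}(\bar\Oa))$ be tangent and small in $C^1$, with smooth data. If $\eta$ solves \eqref{mod} and $R(0)=0$, then $R=0$ on $[0,T]$.
\end{prop}

We now carry out the time derivative in \eqref{mod}. For a field $\psi(t,y)$,
\[
-\pl_t(J^{-\ka}\dv_x\psi)=J^{-\ka}\big(\ka\dv_xv\,\dv_x\psi+(\na_xv)^T:\na_x\psi-\dv_x\psi_t\big).
\]
The term $\curl_xv$ in $\Theta$ turns $(\na_xv)^T$ into $\na_xv$. Thus \eqref{mod} takes the form
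\begin{equation}\label{wave}
\cL_cw(\vp):=\big((I+m)w_{tt}+bw_t,\vp\big)+B(w,\vp)+\int a\na w:\na\vp\,d\mu=\mathbf g(\vp),
\end{equation}
where $c=(m,a)$. With $Q=\pl_\eta^2X(y,0)$, the symmetric form $B$ is
\begin{equation}\label{B}
\begin{split}
B(w,\vp)={}&\int P\big(\na w:\na\vp+\ka\dv w\dv\vp-\dv Q(w,\vp)\big)dy\\
&+\int\sa^\iota\big(\na^2\Phi(w,\vp)+\na\Phi\cdot Q(w,\vp)\big)dy .
\end{split}
\end{equation}
Sources are triples $\ff=(f_0,f_1,G)$, which act by
\[
\ff(\vp)=(f_0,\vp)+\int(f_1\cdot\vp+G:\na\vp)\,d\mu .
\]
We use only the following properties of the nonlinear terms.
\begin{itemize}
\item[(a)] The coefficients $m=M^TM-I=m(y,\eta)$ and $a=a(y,\eta,\na\eta)$ are smooth and symmetric, and they vanish when $(\eta,\na\eta)=0$.
\item[(b)] The three components of $\mathbf g$ are smooth functions of, respectively,
\[
(y,\eta,w,w_t),\qquad(y,\eta,\na\eta,w,\na w,\omega),\qquad(y,\eta,\na\eta,w,\omega).
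\]
Each is a sum of terms $\Psi\omega$ and $\Psi Y_1Y_2$. Here $\Psi$ is smooth, $Y_1$ is an entry of $(\eta,\na\eta,w,w_t,\na w)$, and $Y_2$ is an entry of $(w,w_t,\na w)$.
\end{itemize}

\subsubsection{The linear problem}
For $\la\neq0$ let $H^j$ be the Hilbert space of functions of $t\in\R$ with norm
\[
|z|_j^2=\sum_{i\le j}\int_\R e^{-2\la t}|\pl_t^iz|^2dt .
\]
This is comparable to the $L^2$ norm of $(1+\la^2+\tau^2)^{j/2}$ times the Fourier transform of $e^{-\la t}z$, uniformly in $\la$. Also
\begin{equation}\label{time}
|\la||z|_j\le|z_t|_j,\qquad\sup_te^{-\la t}|z(t)|\les|z|_1 .
\end{equation}
For functions of $(t,y)$ we put
\[
\|z\|_j^2=\int\sa^\iota|z|_j^2dy,\qquad\|z\|_{j,*}^2=\int|z|_j^2d\mu,\qquad[z]_{j,s}=\|z\|_{C^s(\bar\Oa;H^j)} .
\]
Solutions and sources are measured by
\begin{align*}
\cE_j(z)&=\|z\|_{j+1}+\|\na z\|_{j,*},&\cE_j'(\ff)&=\|f_0\|_j+\|f_1\|_{j,*}+\|G\|_{j+1,*},\\
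\cS(z)&=[z]_{k,1+\al},&\cS'(\ff)&=[f_0]_{k,\al}+[f_1]_{k,0}+[G]_{k,\al}.
\end{align*}
These norms are linked by the following inequality, which is proved in the Appendix. For every $\epsilon>0$, uniformly in $\la$,
\begin{equation}\label{interp}
[z]_{k+2,\al}+[\na z]_{k,0}\le\epsilon\,\cS(z)+C_\epsilon\,\cE_K(z).
\end{equation}

We treat two cases together.
\begin{itemize}
\item[(L)] The setting of Theorem \ref{thm-local}. We take $\la\ge1$ large and put $\varpi=1/\la$. We add $C_0(w,\vp)$ to both sides of \eqref{wave} and include it in $B$ and $\mathbf g$, with $C_0$ so large that $B$ is coercive on $V$. Of (b), only the lists of arguments are used in this case.
\item[(G)] The setting of Theorem \ref{thm-global}. We take $\la=-\delta$ with $\delta>0$ small and put $\varpi=1$. Here $B$ is already coercive on $V$, by Lemma \ref{lem-basic}.
\end{itemize}
Consider symmetric coefficients $c=(m,a)$, given on $\R\times\bar\Oa$, such that
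\begin{equation}\label{coef}
\begin{split}
&\|c\|_{C^\al(\bar\Oa;L^\infty(\R))}\le\ve_0,\\
&\|c_t\|_{C^\al(\bar\Oa;H^k(\R))}+\|m_t\|_{L^2(\sa^\iota;H^K(\R))}+\|a_t\|_{L^2(\mu;H^K(\R))}\le R_0 .
\end{split}
\end{equation}
The spaces $H^j(\R)$ here carry no weight.

\begin{prop}\label{prop-lin}
There are $\ve_0,\delta,C>0$ with the following property. Assume \eqref{coef}, with $\la\ge\la_0(R_0)$ in case {\rm(L)} and $R_0\le\ve_0$ in case {\rm(G)}. If $\cE_K'(\ff)+\cS'(\ff)<\infty$, then $\cL_cz=\ff$ has a tangent solution on $\R\times\Oa$ with
\begin{equation}\label{lin-high}
\cE_K(z)\le C\varpi\big(\cE_K'(\ff)+R_0\cS'(\ff)\big),\qquad\cS(z)\le C\big(\cE_K(z)+\cS'(\ff)\big).
\end{equation}
Every tangent solution with $\cE_2(z)<\infty$ satisfies
\begin{equation}\label{lin-low}
\cE_0(z)\le C\varpi\,\cE_0'(\ff),
\end{equation}
and it vanishes for $t\le0$ if $\ff$ does.
\end{prop}

The proof is given in Sections \ref{sec-ell} and \ref{sec-energy}.

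\subsubsection{Existence}
{\em Step 1: an approximate solution.} Let $\eta^{\rm p}$ be the formal Taylor polynomial in $t$, of degree $K+3$, of the field $\eta$. By \eqref{chart} and compatibility it is tangent. Set
\[
\eta^a(t)=\eta^{\rm p}(0)+\int_0^t\chi(s/T_0)\,\pl_s\eta^{\rm p}(s)\,ds,\qquad w^a=\eta^a_t .
\]
In case (G) we take $T_0=1$. In case (L) we have $\eta^{\rm p}(0)=0$, and we fix $T_0$ so small that $c(\eta^a)$ satisfies the first condition in \eqref{coef} with $\ve_0/2$.

For $\eta^a$ we have $R=O(t^{K+2})$, and hence $\Theta=O(t^{K+3})$ by \eqref{cauchy}. Write the first integral in \eqref{mod} as $(R,M\vp)$. It follows that, for $t\ge0$, the functional $\mathbf g(\eta^a)-\cL_{c(\eta^a)}w^a$ is given by a smooth triple $\ff^a=O(t^{K+1})$. We extend $\ff^a$ by zero to $t<0$.

In case (G), $\eta^a$ is constant for $t\ge2$, and only terms containing $\omega$ remain there. Since $\delta<b$, we get $\cE_K'(\ff^a)+\cS'(\ff^a)\les\ve$. In case (L) we replace $\ff^a$ by $\chi(t/T)\ff^a$, whose norms tend to zero as $T\to0$.

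{\em Step 2: the iteration.} We look for $\eta=\eta^a+\zeta$, where $\zeta=\int_0^tz$ and $z=0$ for $t\le0$. Equation \eqref{wave} becomes
\begin{equation}\label{zeq}
\cL_{c(\eta^a+\zeta)}z=\ff^a+\nn,
\end{equation}
where
\[
\nn=\mathbf g(\eta^a+\zeta)-\mathbf g(\eta^a)-\Big(\big(m(\eta^a+\zeta)-m(\eta^a)\big)w^a_{tt},\ 0,\ \big(a(\eta^a+\zeta)-a(\eta^a)\big)\na w^a\Big).
\]
Both $c$ and $\nn$ are smooth functions of $(t,y)$ and $Z=(\zeta,\na\zeta,z,z_t,\na z)$, and $\nn=0$ when $Z=0$. In case (L) we replace $Z$ by $\chi(t)Z$ in these functions. This and the cut-off of $\ff^a$ do not change the equation for $0\le t\le T\le1$.

Given a tangent field $\tilde z$ vanishing for $t\le0$, we evaluate $c$ and $\nn$ at $\tilde z$, and let $z$ be the solution of \eqref{zeq} given by Proposition \ref{prop-lin}. It again vanishes for $t\le0$.

All products are estimated in one way. If at most $K+1=2k-3$ time derivatives are applied to a smooth function of $Z$, then in each resulting term at most one factor carries more than $k-2$ derivatives. By \eqref{time}, the other factors are controlled in $C^\al(\bar\Oa;L^\infty_t)$ by $\cS(\tilde z)$. The exceptional factor is placed in $L^2_t$. It is controlled by $\cE_K(\tilde z)$ in the weighted $L^2$ norms, and by $[\tilde z]_{k+1,\al}+\cS(\tilde z)$ in the H\"older norms. The lists of arguments in (a) and (b) ensure that the numbers of derivatives and the powers of $\sa$ match the definitions of $\cE'_K$ and \eqref{coef}.

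{\em Step 3: case {\rm(G)}.} Let $\cE_K(\tilde z)+\cS(\tilde z)\le\varrho$. We have $\sup_t|\tilde\zeta|\les|\tilde z|_0$, and the same holds for gradients and differences in $y$. So \eqref{coef} holds if $\ve+\varrho$ is small. Every term in (b) contains a factor that decays in time, whence
\[
\cE_K'(\nn)+\cS'(\nn)\les\ve+(\ve+\varrho)^2 .
\]
By \eqref{lin-high}, the ball of radius $\varrho=C\ve$ is preserved if $C$ is large and $\bar\ve$ is small.

For two elements $\tilde z_1,\tilde z_2$ of the ball, the difference of their images solves
\begin{equation}\label{diff}
\cL_{c_1}(z_1-z_2)=\nn_1-\nn_2-\big((m_1-m_2)\pl_t^2z_2,\ 0,\ (a_1-a_2)\na z_2\big).
\end{equation}
On the right, the differences of $(\tilde z,\tilde z_t,\na\tilde z)$ are multiplied by factors that are $O(\ve)$ together with their time derivatives. The differences of $(\tilde\zeta,\na\tilde\zeta)$ are multiplied by factors that are $O(\ve)$ in the norm $[\,\cdot\,]_{1,0}$. Hence \eqref{lin-low} gives $\cE_0(z_1-z_2)\les\ve\,\cE_0(\tilde z_1-\tilde z_2)$. The ball is complete for $\cE_0$, so there is a fixed point.

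{\em Step 4: case {\rm(L)}.} Constants in this step may depend on $\eta^a$, but not on $\la$. Suppose that $\cE_K(\tilde z)+\cS(\tilde z)\le\varrho$, with $e^{2\la}\varrho$ small. Then the unweighted norms of $\chi\tilde Z$ are small, and \eqref{coef} holds with $R_0$ depending only on $\eta^a$.

We write $\nn=\Psi(t,y,\chi\tilde Z)\,\chi\tilde Z$ with $\Psi$ smooth, and put the weight $e^{-\la t}$ on the last factor. Using \eqref{time} and \eqref{interp}, we get
\begin{align*}
\cE_K'(\nn)&\le C\big(\cE_K(\tilde z)+\cS(\tilde z)\big),\\
\cS'(\nn)&\le C\big([\tilde z]_{k+1,\al}+[\na\tilde z]_{k,0}+[\tilde\zeta]_{k,1+\al}\big)\le C(\epsilon+\la^{-1})\cS(\tilde z)+C_\epsilon\cE_K(\tilde z).
\end{align*}
Let $\ve_T=\cE'_K(\ff^a)+\cS'(\ff^a)$. For a fixed small $\epsilon$ and large $\la$, \eqref{lin-high} gives
\begin{align*}
\cE_K(z)&\le C\la^{-1}\big(\cE_K(\tilde z)+\cS(\tilde z)+\ve_T\big),\\
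\cS(z)&\le C\cE_K(z)+\tfrac14\cS(\tilde z)+C_1\cE_K(\tilde z)+C\ve_T ,
\end{align*}
with $C_1\ge1$. For large $\la$, the norm $\cS+4C_1\cE_K$ of $z$ is therefore at most half that of $\tilde z$, plus $C\ve_T$. We fix $\la$, then $\varrho$, then $T$, and obtain an invariant ball.

The right side of \eqref{diff} is bounded in $\cE_0'$ by $C\cE_0(\tilde z_1-\tilde z_2)$. By \eqref{lin-low} the map is a contraction for $\cE_0$, provided $\la$ was chosen large enough. So there is a fixed point in this case too.

{\em Step 5: conclusion.} In both cases $\eta$ solves \eqref{mod}, has the prescribed data, and satisfies $R(0)=0$. Since $\cS(z)<\infty$, we have $\eta\in C^k_tC^{1,\al}_y$. By Proposition \ref{prop-equiv}, $x$ solves \eqref{lag}. In case (G), \eqref{time} gives \eqref{decay}.

\subsubsection{Uniqueness}
Suppose a second solution agrees with the one just constructed up to a time $t_0$. For a short time after $t_0$ it has a small $\eta$, so both solve \eqref{wave}. The differences $\zeta$ and $z=\zeta_t$ satisfy $\cL_cz=(f_0,f_1,G)$, where by (a) and (b)
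\[
|f_0|\le C(|\zeta|+|z|+|z_t|),\qquad|f_1|+|G|+|G_t|\le C(|\zeta|+|\na\zeta|+|z|+|z_t|+|\na z|).
\]
Test with $z_t$ and integrate the term containing $G$ by parts in time. Gr\"onwall's inequality for $(z_t,z_t)+\|z\|_V^2+\|\zeta\|_V^2$ gives $z=0$ for a short time after $t_0$. Hence the two solutions agree on the whole interval.

\subsubsection{The Eulerian solution and its limit}
By \eqref{lag-a},
\begin{equation}\label{gradh}
\na_x(h+\Phi)=-(v_t+bv).
\end{equation}
The right side is $C^{1,\al}$, so $h(t)\in C^{2,\al}$. On $\Gamma$ we have $\na_xh=J^{-\ka}F^{-T}\na\sa$. Since $x$ is close to the identity in $C^1$, the vacuum is physical and the angle is acute.

In case (G), \eqref{gradh} shows that the limit enthalpy on $\Oa_\infty=x_\infty(\Oa)$ is $\sa+c_\infty$ for a constant $c_\infty$. The connected open set $\Oa_\infty$ lies in $\cC\cap\{\sa>-c_\infty\}$, and its boundary lies in $\pl\cC\cup\{\sa=-c_\infty\}$. So it is a component of that set, and it meets $\Oa$. If $c_\infty>0$, then $\Oa_\infty\supset\Oa$ and the limit has more mass than the equilibrium. If $c_\infty<0$, then $\Oa_\infty\subset\Oa$ and it has less. Thus $c_\infty=0$ and $\Oa_\infty=\Oa$, and $x_\infty$ preserves $\Gamma$ and $W$. The estimates in Theorem \ref{thm-euler} now follow from \eqref{decay} and \eqref{gradh}. \hfill$\Box$

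\subsection{Elliptic estimates near the contact line}\label{sec-ell}

The aim of this subsection is the following estimate. Complex-valued fields are allowed.

\begin{prop}\label{prop-sch}
Let $(\Oa,\sa)$ be acute and $s\in\mathbb C$. Suppose that $w\in V$ satisfies $B(w,\vp)+s(w,\vp)=\ff(\vp)$ for all real $\vp\in V$, where $f_0,G\in C^\al(\bar\Oa)$ and $f_1\in C^0(\bar\Oa)$. Then $w\in C^{1,\al}(\bar\Oa)$, and
\[
\|w\|_{C^{1,\al}}\le C(s)\big(\|f_0\|_{C^\al}+\|f_1\|_{C^0}+\|G\|_{C^\al}+\|w\|_{L^2(\mu)}\big).
\]
\end{prop}

\subsubsection{Preliminaries}
Away from $\Gamma$ the system is strongly elliptic. On the wall it has a Dirichlet condition for the normal component and the natural condition for the others. There the estimate is classical, in the interior and up to the wall (cf.\ \cite{ADN,Gi}).

Near a point of $\Gamma$ we use coordinates with $y_1=\sa$. At a contact point we also take $y_2=-d$, and we express $w$ in an orthonormal frame whose second vector is $N$. The domain becomes one of the cones
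\[
\cK=\{y_1>0\}\ \text{ with }\ \Sigma=\{y_1=0\},\qquad\text{or}\qquad\cK=\{y_1>0,\ y_2>0\}\ \text{ with }\ \Sigma=\{y_1=y_2=0\}.
\]
In the second case, tangent means that $w_2=0$ on $\{y_2=0\}$. In the first case there is no constraint. With $d\mu=y_1^{\iota+1}dy$, the equation reads
\begin{equation}\label{loc}
\int_\cK\Big[(a\na w+a_1w-G):\na\vp+\big(a_2\na w-f_1+y_1^{-1}(a_3w-f_0)\big)\cdot\vp\Big]d\mu=0
\end{equation}
for tangent $\vp$ with compact support in a ball. In this subsection $a$ denotes the full principal tensor, which is real and positive definite. Testing with $w$ times the square of a cut-off function, and using Hardy's inequality \eqref{hardy} for the terms with $y_1^{-1}$, we obtain Caccioppoli's inequality
\begin{equation}\label{cacc}
\int_{\cK\cap B_r}|\na w|^2d\mu\le C_r\int_{\cK\cap B_{2r}}\big(|w|^2+|f_0|^2+|f_1|^2+|G|^2\big)d\mu .
\end{equation}
We write $\langle w\rangle_{y_0,r}$ for the square root of the $\mu$-average of $|w|^2$ over $\cK\cap B_r(y_0)$, and $\langle w\rangle_r$ when $y_0=0$.

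By the \emph{model problem} we mean \eqref{loc} with constant $a$ and $a_1=a_2=a_3=0$. In the half-space, every positive definite $a$ is called \emph{admissible}. In the quadrant, $a$ is \emph{admissible} if a linear change of coordinates and a rotation of the components turn the problem into a positive multiple of
\begin{equation}\label{lame}
\int_{S\times\R^{n-2}}\sa^{\iota+1}(\na w:\na\vp+\ka\dv w\dv\vp)\,dy,\qquad w\cdot N=0\ \text{ on }\{\vt=\theta\}.
\end{equation}
Here $S=\{0<\vt<\theta\}$ is a sector in polar coordinates $(r,\vt)$, $\sa=r\sin\vt$, and $\nu(\theta)>1+\al$. By \eqref{B} and \eqref{alpha}, the tensors obtained by freezing the coefficients at contact points are admissible.

\begin{lem}\label{lem-model}
Let $a$ be admissible.
\begin{itemize}
\item[(i)] For constant $f_0$ and $G$, and $f_1=0$, the model problem has a tangent linear solution $\sM y$ which is invariant under translations along $\Sigma$. It can be chosen with $|\sM|\le C(|f_0|+|G|)$, uniformly for $a$ in a compact set of admissible tensors.
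\item[(ii)] A tangent solution of the homogeneous model problem in $\cK$, locally of finite energy, with $\langle w\rangle_r\le Cr^{1+\al}$ for $r\ge1$, is affine.
\end{itemize}
\end{lem}

\begin{lem}\label{lem-local}
Let the coefficients in \eqref{loc} have Lipschitz norm at most $\Lambda$ in $\cK\cap B_1$, and let $a\ge\Lambda^{-1}$. In the quadrant, assume that $a(y_0)$ lies in a compact set $\mathfrak A$ of admissible tensors for $y_0\in\Sigma\cap B_1$. Then every tangent finite energy solution in $\cK\cap B_1$ satisfies
\[
\|w\|_{C^{1,\al}(\cK\cap B_{1/32})}\le C(\Lambda,\mathfrak A)\big(\|f_0\|_{C^\al}+\|f_1\|_{C^0}+\|G\|_{C^\al}+\|w\|_{L^2(\mu)}\big).
\]
\end{lem}

Proposition \ref{prop-sch} follows from Lemma \ref{lem-local} by a finite covering. The two lemmas are proved first in the half-space and then in the quadrant. The proofs in the quadrant use Lemma \ref{lem-local} in the half-space.

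\subsubsection{Proof of Lemma \ref{lem-model}}
{\em Step 1: linear solutions.} The map $\sM y$ is a solution if and only if $(\iota+1)(a\sM-G)\na\sa=-f_0$ and, when there is a wall, the tangential part of $(a\sM-G)N$ vanishes. In the half-space this system is solved by $\sM=\mathsf m\otimes e_1$, since $a$ is positive definite.

For \eqref{lame}, let $\tau$ be the unit vector along the ray $\{\vt=\theta\}$, so that $\na\sa=\cos\theta\,N+\sin\theta\,\tau$. We take $\sM=0$ on $\Sigma$, impose the tangency condition $N\cdot\sM\tau=0$, and put $\mathsf T=a\sM=\sM+\ka(\operatorname{tr}\sM)I$. The condition on the wall prescribes the tangential part of $\mathsf TN$. Since $N\cdot\mathsf T\tau=0$ and $\sin\theta\cos\theta\ne0$, the condition on $\mathsf T\na\sa$ then prescribes $N\cdot\mathsf TN$ and the tangential part of $\mathsf T\tau$. This determines the off-diagonal entries of $\sM$. The two diagonal entries solve a system with the invertible matrix
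\[
\begin{pmatrix}1+\ka&\ka\\ \ka&1+\ka\end{pmatrix}.
\]
The uniform bound holds because invertibility is an open condition.

{\em Step 2: reduction of {\rm(ii)}.} We claim that a solution as in (ii) which is invariant along $\Sigma$ is constant. Assume this for the moment.

By difference quotients and the scaled form of \eqref{cacc}, every derivative $\pl^jw$ along $\Sigma$ is a solution, with $\langle\pl^jw\rangle_r\les r^{1+\al-j}$. For large $j$ this forces $\pl^jw=0$, so $w$ is a polynomial in the variables of $\Sigma$. Its leading coefficients are invariant solutions, hence constants. By the growth bound they vanish if the degree is at least two. So $w$ is the sum of an invariant field and a tangent linear map. The invariant field solves the model problem with a constant $G$. Subtracting the solution from (i) and using the claim again, we see that $w$ is affine.

In the half-space the claim is immediate. The equation gives $\pl_1w=\text{const}\cdot y_1^{-\iota-1}$, which has finite energy only if it vanishes.

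{\em Step 3: smoothness away from the corner.} Now let $w$ be an invariant solution of \eqref{lame}. It is smooth where $\sa>0$. Near a point of $\{\vt=0,\ r>0\}$ use half-space coordinates $(y_1,y')$. All derivatives of $w$ in $y'$ are solutions, so they are $C^{1,\al}$ by Lemma \ref{lem-local} in the half-space. Integrating the equation in $y_1$ gives
\[
(a\na w)e_1=-y_1\int_0^1s^{\iota+1}\dv_{y'}(a\na w)(sy_1,y')\,ds .
\]
If all $y'$-derivatives of $w$ are $C^j$, then the right side and its $y'$-derivatives are $C^j$. So all $y'$-derivatives of $w$ are $C^{j+1}$. Thus $w$ is smooth in $\bar S\setminus\{0\}$.

{\em Step 4: scalar equations in the sector.} Let $q$ be smooth in $\bar S\setminus\{0\}$, with $\dv(\sa^c\na q)=0$. We record two facts.

(D) Suppose that $c\ge\iota+2$, that $q=0$ on the wall, and that $\langle q\sin^{c-\iota-1}\vt\rangle_r\le Cr^\beta$ for $r\ge1$, where $\beta<\nu_1(c,\theta)$. Then $q=0$.

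Indeed, $q_j(r)=\int_0^\theta q\,e_j\sin^c\vt\,d\vt$ solves an Euler equation, so $q_j=Ar^{\nu_j}+A'r^{-\nu_j-c}$. By the Cauchy--Schwarz inequality, $\int_0^r|q_j(s)|^2s^{\iota+2}ds\le C_jr^{\iota+3+2\beta}$ for $r\ge1$. Finiteness at $0$ gives $A'=0$, and the growth gives $A=0$.

(N) Suppose that $\pl_\vt q=0$ on the wall. Then $\sa^{-1}\pl_\vt q$ is smooth in $\bar S\setminus\{0\}$, vanishes on the wall, and solves the equation with $c+2$ in place of $c$. If it vanishes identically, then $q=A+A'r^{-c}$.

Indeed, the equation gives $\pl_\vt q=0$ at $\vt=0$, which implies the smoothness. It reads
\[
q_{rr}+(c+1)r^{-1}q_r+r^{-2}A_cq=0,\qquad A_c=\pl_\vt^2+c\cot\vt\,\pl_\vt .
\]
The assertions follow from the identity $DA_c=(A_{c+2}-c-1)D$ for $D=(\sin\vt)^{-1}\pl_\vt$.

{\em Step 5: proof of the claim in the wedge.} By \eqref{cacc}, $\langle\na w\rangle_r\les r^\al$ for $r\ge1$. The components of $w$ along $\Sigma$ decouple. Each solves $\dv(\sa^{\iota+1}\na q)=0$ with the Neumann condition. By (N), and by (D) with $c=\iota+3$ and $\beta=\al$, it equals $A+A'r^{-\iota-1}$. Finite energy gives $A'=0$.

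It remains to treat the planar part, which we still call $w$. Put
\[
\xi=\pl_1w_2-\pl_2w_1,\qquad\pi=\ka\sa\dv w+w\cdot\na\sa=\ka\sa^{1-\iota}\dv(\sa^\iota w).
\]
Since $\sa$ is linear, the system can be written as
\begin{equation}\label{split}
\na\pi+\sa^{-\iota}\na^\perp(P\xi)=0,\qquad\na^\perp=(-\pl_2,\pl_1).
\end{equation}
Taking the curl gives $\sa\Delta\xi+(\iota+2)\na\sa\cdot\na\xi=0$. On the wall $N\cdot\pl_\tau w=0$ and $\tau\cdot\pl_Nw=0$, so $\xi=0$ there. By (D) with $c=\iota+2$ and $\beta=\al$, we get $\xi=0$.

By \eqref{split}, $\pi$ is constant. Since $\tau\cdot\na\sa\ne0$, we can subtract a multiple of $\tau$ from $w$ so that $\pi=0$. Then $w=\na q$, where $\dv(\sa^\iota\na q)=0$ with the Neumann condition. We have $|\sa^{-1}\pl_\vt q|\sin\vt\le|w|$ and $1+\al<\nu(\theta)$. So (N), and (D) with $c=\iota+2$ and $\beta=1+\al$, give $q=A+A'r^{-\iota}$. Finite energy of $w$ gives $A'=0$. This proves the claim. \hfill$\Box$

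\subsubsection{Proof of Lemma \ref{lem-local}}
We normalize the sum of norms on the right side to be $1$.

{\em Step 1: subtracting affine maps.} For $y_0\in\Sigma\cap B_{1/2}$, let $\mathcal A(y_0)$ be the set of tangent affine maps $\ell$ such that
\[
\int_\cK\Big[(a\na\ell+a_1\ell-G)(y_0):\na\vp+y_1^{-1}(a_3\ell-f_0)(y_0)\cdot\vp\Big]d\mu=0
\]
for all test fields $\vp$. Put $|\ell|=|\ell(y_0)|+|\na\ell|$. By Lemma \ref{lem-model}(i), this affine space contains an element with $|\ell|\les1$.

For $\ell\in\mathcal A(y_0)$, the field $w-\ell$ solves \eqref{loc} with new data. These are $f_1-a_2\na\ell$, and the differences between $G-a\na\ell-a_1\ell$, $f_0-a_3\ell$ and their values at $y_0$. Hence, for $r\le1$ and $A>0$, the field
\begin{equation}\label{resc}
\tilde w(y)=A^{-1}r^{-1-\al}(w-\ell)(y_0+ry)
\end{equation}
solves \eqref{loc} with coefficients $a,ra_1,ra_2,ra_3$ evaluated at $y_0+ry$. On each fixed ball, the norms of its data in the statement of the lemma are at most
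\begin{equation}\label{datasize}
CA^{-1}(1+r^{1-\al}|\ell|).
\end{equation}

{\em Step 2: expansion at $\Sigma$.} We claim that
\[
E(r)=r^{-1-\al}\min_{\ell\in\mathcal A(y_0)}\langle w-\ell\rangle_{y_0,r}
\]
is bounded for $0<r\le1/2$ by a constant depending only on $\Lambda$ and $\mathfrak A$. Otherwise there are equations, solutions $w_j$, points $y_j\in\Sigma$ and radii $r_j\to0$ with
\[
A_j:=E_j(r_j)=\max_{r_j\le r\le1/2}E_j(r)\to\infty .
\]
Minimizers at two radii $r,r'$ with $r_j\le r\le r'\le2r$ differ by $O(A_jr^{1+\al})$ on $B_r(y_j)$. The minimizer at radius $1/2$ is bounded. Summing over dyadic radii, we find that the minimizer $\ell_j$ at radius $r_j$ satisfies $|\ell_j|\les A_j$. We also find that the fields $\tilde w_j$, defined by \eqref{resc} with $(r,A,\ell)=(r_j,A_j,\ell_j)$, satisfy
\[
\langle\tilde w_j\rangle_1=1,\qquad\langle\tilde w_j\rangle_r\les r^{1+\al}\quad\text{for }1\le r\le1/(2r_j).
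\]
By \eqref{datasize}, their data tend to zero locally uniformly. By \eqref{cacc}, a subsequence converges locally, weakly in the energy space and strongly in $L^2(\mu)$. The limit solves the homogeneous model problem for an admissible tensor. By Lemma \ref{lem-model}(ii), it is an affine map $\mathsf c+\sM y$.

Lemma \ref{lem-model}(i), applied to the tensors frozen at $y_j$, now gives matrices $\sM_j\to\sM$ such that
\[
\ell_j+A_jr_j^{1+\al}\big(\mathsf c+\sM_j(y-y_j)/r_j\big)\in\mathcal A(y_j).
\]
Minimality of $\ell_j$ yields $1\le\langle\tilde w_j-\mathsf c-\sM_jy\rangle_1\to0$, a contradiction.

So $E$ is bounded. Summing again over dyadic radii, we see that the minimizers converge as $r\to0$ to a map $\ell_{y_0}\in\mathcal A(y_0)$ with
\begin{equation}\label{pointwise}
|\ell_{y_0}|\les1,\qquad\langle w-\ell_{y_0}\rangle_{y_0,r}\les r^{1+\al}.
\end{equation}
Comparing two such expansions on a ball of radius $2|y_0-y_0'|$ gives
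\begin{equation}\label{jets}
|\na\ell_{y_0}-\na\ell_{y_0'}|\les|y_0-y_0'|^\al\qquad\text{for }y_0,y_0'\in\Sigma\cap B_{1/32}.
\end{equation}

{\em Step 3: points off $\Sigma$.} Let $y\in\cK\cap B_{1/32}$, let $y_0$ be its projection on $\Sigma$, and put $r=|y-y_0|$. Take $A=1$ and $\ell=\ell_{y_0}$ in \eqref{resc}. By \eqref{datasize} and \eqref{pointwise}, the data of $\tilde w$ and its $L^2(\mu)$ norm are bounded on $B_4$.

The set $\cK\cap B_{1/2}((y-y_0)/r)$ stays away from $\Sigma$. In the half-space, the classical interior estimate bounds $\tilde w$ in $C^{1,\al}$ on this set. In the quadrant, the same bound follows by covering the set with balls on which either the classical estimates or the half-space case of the lemma apply. Scaling back, we get
\[
|w(y)|\les1,\qquad|\na w(y)-\na\ell_{y_0}|\les r^\al,
\]
and the $C^\al$ seminorm of $\na w$ on $\cK\cap B_{r/2}(y)$ is bounded. Together with \eqref{jets}, this proves the lemma. \hfill$\Box$

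\subsection{Energy estimates}\label{sec-energy}

We prove Proposition \ref{prop-lin}. For a Hilbert space $H$, the norm of $C^s(\bar\Oa;H)$ is equivalent to the supremum of $\|(z,e)_H\|_{C^s}$ over unit vectors $e\in H$. Hence bounded linear maps between scalar H\"older spaces extend to $H$-valued functions. In particular, Proposition \ref{prop-sch} holds for such functions, with a constant independent of $H$.

{\em Step 1: the basic estimate.} Let $\beta=0$ in case (L) and $\beta=b/2$ in case (G). We test $\cL_cz=\ff$ with $e^{-2\la t}(z_t+\beta z)$ and integrate over $t\in\R$. After integration by parts in time, the left side is
\[
(\la+b-\beta)\|z_t\|_0^2+(\la+\beta)\int_\R e^{-2\la t}B(z,z)\,dt+\beta\la(2\la+b)\|z\|_0^2,
\]
up to an error bounded by $C\big(\ve_0(|\la|+\beta)+R_0\big)\cE_0(z)^2$. The form $B$ is coercive. So the left side is at least $C^{-1}\varpi^{-1}\cE_0(z)^2$, if $\ve_0$ and $\delta$ are small and, in case (L), $\la$ is large.

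On the right side we move the time derivative in $G:\na z_t$ onto $e^{-2\la t}G$. By \eqref{time}, the result is at most $C\cE_0'(\ff)\cE_0(z)$. This proves \eqref{lin-low}.

The same computation on $(-\infty,0)$ produces, in addition, the boundary term
\[
\tfrac12(z_t,z_t)+\beta(z_t,z)+\beta(\la+\tfrac b2)(z,z)+\tfrac12B(z,z)
\]
at $t=0$, up to a relative error $O(\ve_0)$. This term is nonnegative in both cases. So $z=0$ for $t\le0$ if $\ff=0$ there.

{\em Step 2: estimates for a truncated problem.} Let $\Pi$ cut off the Fourier transform of $e^{-\la t}z$ to $|\tau|\le\Lambda$. It is an orthogonal projection in each $H^j$ and commutes with $\pl_t$. Suppose that
\begin{equation}\label{trunc}
z=\Pi z\ \text{ is tangent},\qquad\cS(z)<\infty,\qquad\Pi\cL_cz=\Pi\ff .
\end{equation}
All time derivatives of $z$ then have finite norms. We prove \eqref{lin-high} with constants independent of $\Lambda$.

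Apply $\pl_t^j$, $j\le K$, to the equation and test as in Step 1. The projection drops out, since the test field lies in its range. The commutators contribute the $\|\cdot\|_{0,*}$ norms of
\[
\pl_t^ia\,\na\pl_t^lz\qquad(i\ge1,\ i+l\le K+1)
\]
and the $\|\cdot\|_0$ norms of
\[
\pl_t^im\,\pl_t^lz\qquad(1\le i\le K,\ i+l\le K+2).
\]
If $i\le k$, the first factor is bounded by $CR_0$ and the second is controlled by $\cE_K(z)$. If $i>k$, then $l\le k-3$. In that case the second factor, multiplied by $e^{-\la t}$, is bounded by $C\cS(z)$, and the first is controlled in $L^2$ by \eqref{coef}. Therefore
\begin{equation}\label{Eest}
\cE_K(z)\les\varpi\big(\cE_K'(\ff)+R_0\cE_K(z)+R_0\cS(z)\big).
\end{equation}

Next we keep only $B(z,\vp)$ on the left side of the equation, and apply Proposition \ref{prop-sch} with $s=0$ and values in $H^k$. By Leibniz's rule, \eqref{time} and \eqref{coef}, multiplication by $m$ or $a$ has norm at most $C(\ve_0+\varpi R_0)$ on $C^\al(\bar\Oa;H^k)$. Hence
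\[
\cS(z)\les\cS'(\ff)+[z]_{k+2,\al}+(\ve_0+\varpi R_0)\cS(z)+\cE_K(z).
\]
Since $\ve_0+\varpi R_0$ is small, \eqref{interp} gives $\cS(z)\les\cE_K(z)+\cS'(\ff)$. Inserting this in \eqref{Eest} proves \eqref{lin-high} for \eqref{trunc}.

{\em Step 3: solving the truncated problem.} First let $c=0$. After the Fourier transform the operator is $B+s(\tau)(\cdot,\cdot)$, where
\[
s(\tau)=(\la+i\tau)^2+b(\la+i\tau).
\]
This form is injective on the complexification of $V$. Indeed, $\operatorname{Im}s=\tau(2\la+b)\ne0$ for $\tau\ne0$, and $B+s(0)(\cdot,\cdot)$ is coercive. By compactness of $V\subset L^2(\sa^\iota)$ the form is invertible. By Proposition \ref{prop-sch} its inverse maps H\"older data boundedly into $C^{1,\al}$, and the same holds for $H^k$-valued data.

Fix $\tau_0$. On functions whose frequencies are close to $\tau_0$, multiplication by $s(\tau)-s(\tau_0)$ is a small operator in $H^k$. So for sources with such frequencies, \eqref{trunc} is solved by a Neumann series. Finitely many such intervals cover $[-\Lambda,\Lambda]$, and this solves \eqref{trunc} for $c=0$.

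For general $c$, consider the operators $\Pi\cL_{\varsigma c}$, $0\le\varsigma\le1$. They map the Banach space of tangent fields $z=\Pi z$, with norm $\cS$, boundedly into the space of functionals $\Pi\ff$, with the quotient norm induced by $\cS'$. On the range of $\Pi$ we have $\cE_K'\le C(\Lambda,\la)\cS'$. So Step 2 bounds these operators from below, uniformly in $\varsigma$. The operator with $\varsigma=0$ is onto. By the method of continuity, so is the one with $\varsigma=1$.

{\em Step 4: removing the truncation.} Let $\Lambda\to\infty$. By Step 2, a subsequence of the solutions of \eqref{trunc} converges weakly for the norm $\cE_K$, and the limit solves $\cL_cz=\ff$. Balls for $\cS$ are convex and closed for $\cE_K$, hence weakly closed. So the limit obeys the bounds of Step 2 in terms of $\ff$. The second inequality in \eqref{lin-high} also follows: the truncated solutions converge to $z$ strongly in $\cE_K$ whenever $\ff$ and $c$ have one more time derivative, and in general we argue directly. Namely, $\cS(z)$ and $\cE_K(z)$ are finite, so $[z]_{k+2,\al}$ is finite by \eqref{interp}, and the last part of Step 2 applies to $z$ itself without $\Pi$. This completes the proof of Proposition \ref{prop-lin}. \hfill$\Box$

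\subsection{Curl estimates}\label{sec-curl}

We prove Proposition \ref{prop-equiv}. Constants may now depend on $\eta$ and $T$.

{\em Step 1: second derivatives.} We first show that
\begin{equation}\label{H2}
\sup_{0\le t\le T}\int\sa^{\iota+2}\big(|\na^2\eta|^2+|\na^2w|^2\big)dy<\infty .
\end{equation}
Cover $\Oa$ by Whitney balls $D$ relative to $\Gamma$, with bounded overlap. The radius $r$ of each ball is a small multiple of the value of $\sa$ at its center. If $D$ is close to the wall, flatten the wall and rotate the frame as in Section \ref{sec-ell}.

For fixed $t$, equation \eqref{wave} divided by $r^{\iota+1}$ reads
\[
\dv(\mathfrak a\na w+\mathfrak g)=O(r^{-1})\quad\text{in }2D .
\]
Here $\mathfrak a$ is uniformly positive definite. Both $\mathfrak a$ and $\mathfrak g$ are smooth functions of $(t,y,\eta,\na\eta,w)$, with $y$-derivatives $O(r^{-1})$, and $\na w$ is bounded. Let $\phi$ be a cut-off function for $D$, and let $\delta_s$ be a difference quotient parallel to the wall. The usual test field $\delta_{-s}(\phi^2\delta_sw)$ gives
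\[
\|\phi\,\delta_s\na w(t)\|_{L^2}\le C\|\phi\,\delta_s\na\eta(t)\|_{L^2}+Cr^{n/2-1}.
\]
Since $\eta_t=w$ and $\eta(0)$ is smooth, Gr\"onwall's inequality bounds both norms by $Cr^{n/2-1}$. For an interior ball this covers all directions.

At the wall, the equation now gives the same bound for the gradient of the normal flux $\mathfrak t=(\mathfrak a\na w+\mathfrak g)N$. The normal derivative $\pl_Nw$ is a smooth function of $t,y,\mathfrak t,\eta,\na\eta,w$ and the tangential derivatives of $w$. So normal difference quotients satisfy
\[
\|\delta_s\pl_Nw\|_{L^2(D)}\le C\|\delta_s\pl_N\eta\|_{L^2(D)}+Cr^{n/2-1},
\]
and Gr\"onwall's inequality applies again. Thus the integral in \eqref{H2} over $D$ is at most $Cr^{\iota+n}\le C\int_{D\cap\Oa}\sa^\iota$. Summing over $D$ proves \eqref{H2}.

{\em Step 2: an energy estimate for $R$ and $\Theta$.} By \eqref{H2}, the gradients of $h=\sa J^{-\ka}$ and $h_t=-\ka h\dv_xv$ are bounded in $L^2(\sa^\iota)$. So are $R$ and $R_t$. Hence \eqref{mod} says that
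\begin{equation}\label{Rt}
(\tilde R,\psi)=-\int PJ^{-\ka}\,\Theta:\na_x\psi\,dy,\qquad\tilde R=R_t+(M_tM^{-1})^TR,
\end{equation}
for all $C^1$ fields $\psi$ that are tangent to $\pl\cC$ at $x$.

The tangency condition can be dropped. Given any $\psi\in C^1$, apply \eqref{Rt} to $\psi-\chi(d/s)(\psi\cdot N)N$, with $d$ and $N$ evaluated at $x$. The only term of size $s^{-1}$ in the gradient of this field is a multiple of $N\otimes N$. It is annihilated by the antisymmetric matrix $\Theta$. Letting $s\to0$ gives \eqref{Rt} for $\psi$.

In particular $(\tilde R,\na_xq)=0$ for smooth functions $q$ of $x$. By density this holds for $q=h$. Taking also $\psi=v_t+bv+\na\Phi(x)$, and adding, we get
\[
(\tilde R,R)=-\frac12\int PJ^{-\ka}\,\Theta:\curl_x(v_t+bv)\,dy .
\]
By \eqref{cauchy}, $\curl_x(v_t+bv)=\Theta_t+O(|\Theta|)$. Consequently the quantity
\[
\mathcal V(t)=\frac12(R,R)+\frac14\int PJ^{-\ka}|\Theta|^2dy
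\]
satisfies $\mathcal V'\le C\mathcal V$. Since $\mathcal V(0)=0$, we conclude that $R=0$ and $\Theta=0$. \hfill$\Box$

\section{The motions with an obtuse contact angle}

\subsection{Main result}
For $\theta>\pi/2$ we have $\nu(\theta)<1$. This destroys the conclusion of Theorem \ref{thm-global}, even for perturbations supported away from the boundary.

\begin{thm}\label{thm-obtuse}
Let $n=2$, $b>0$ and $\Phi=gx_2$ with $g>0$. Let $(\Oa,\sa)$ be a stationary configuration with $\Oa$ simply connected. Suppose that the wall is straight near a contact point at which $\theta>\pi/2$. Then there is $\xi\in C_c^\infty(\Oa;\R^2)$ with the following property. There are no constants $C,\delta>0$ for which the conclusion of Theorem \ref{thm-global}, even with $C^1$ in place of $C^{1,\al}$, holds for the compatible data $(\mathrm{id}+\ve\xi,0)$ along a sequence $\ve\to0$.
\end{thm}

\subsection{Proof of Theorem \ref{thm-obtuse}}
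Let $\mathbf P$ be the orthogonal projection of $L^2(\sa^\iota)$ onto the complement of the gradients of smooth functions.

{\em Step 1.} We show that if the conclusion holds for a given $\xi$, then $\mathbf P\xi$ is Lipschitz. By \eqref{decay}, a subsequence of $(x_\infty-\mathrm{id})/\ve$ converges uniformly to a Lipschitz field $Y$. The map $x_\infty$ preserves the measure $\sa^\iota dy$, so $(Y,\na q)=0$ for all smooth $q$.

The initial vorticity vanishes, so $F^TF_t$ is symmetric by \eqref{cauchy}. Since $F=I+O(\ve)$ and $F_t=O(\ve e^{-\delta t})$, integration in time gives $\curl(x_\infty-x_0)=O(\ve^2)$. Hence $\curl(Y-\xi)=0$. So $Y-\xi$ is a gradient, and $Y=\mathbf P\xi$.

{\em Step 2.} We find $\xi$ for which $\mathbf P\xi$ is not Lipschitz. Near the contact point, $\Oa$ is a sector of radius $2r_0$, and $\sa$ is a multiple of $r\sin\vt$. Let $e$ be the first eigenfunction of \eqref{SL} with $c=\iota+2$, so that $\nu=\nu(\theta)\in(0,1)$. Put
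\[
\Psi=\sa^{\iota+1}r^\nu e(\vt),\qquad Y_*=\sa^{-\iota}\na^\perp\Psi .
\]
By \eqref{SL}, $Y_*$ is curl free. It is homogeneous of degree $\nu$, so $Y_*=\na q_*$ with $q_*=r^{\nu+1}e_*(\vt)$. Since $\Psi$ vanishes on both sides of the sector, $q_*$ solves $\dv(\sa^\iota\na q_*)=0$ with the Neumann condition.

With $\chi_0=\chi(r/r_0)$, the bounded field
\[
\xi_*=\sa^{-\iota}\na^\perp(\chi_0\Psi)-\na(\chi_0q_*)
\]
vanishes for $r<r_0$. Its projection is $\mathbf P\xi_*=\sa^{-\iota}\na^\perp(\chi_0\Psi)$, which equals $Y_*$ for $r<r_0$.

Now let $\xi\in L^2(\sa^\iota)$ be any field vanishing for $r<r_0$. There $\mathbf P\xi=\na q$, where $q$ is a weak solution of the same Neumann problem. Testing with $e_*(\vt)$ times functions of $r$ shows that $\int_0^\theta q\,e_*\sin^\iota\vt\,d\vt$ is a combination of $r^{\nu+1}$ and $r^{-\nu-1-\iota}$. The second power is excluded because $\na q\in L^2(\sa^\iota)$. Differentiating in $r$, we get
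\begin{equation}\label{sing}
\int_0^\theta(\mathbf P\xi\cdot e_r)\,e_*\sin^\iota\vt\,d\vt=A(\xi)\,r^\nu,\qquad0<r<r_0 .
\end{equation}
The functional $A$ is continuous in $L^2(\sa^\iota)$, and $A(\xi_*)\ne0$. By density, $A(\xi)\ne0$ for some $\xi\in C_c^\infty(\Oa)$ vanishing for $r<r_0$. If $\mathbf P\xi$ were Lipschitz, the left side of \eqref{sing} would be a Lipschitz function of $r$. This is impossible, since $0<\nu<1$. \hfill$\Box$

\setcounter{equation}{0}
\setcounter{thm}{0}
\renewcommand{\theequation}{A-\arabic{equation}}
\renewcommand{\thethm}{A-\arabic{thm}}
\section*{Appendix}

\noindent{\bf The Hardy inequality.} For $w$ with bounded support in either cone $\cK$, Hardy's inequality in the variable $y_1$ gives
\begin{equation}\label{hardy}
\int_\cK y_1^{\iota-1}|w|^2dy\le\frac4{\iota^2}\int_\cK y_1^{\iota+1}|\pl_1w|^2dy .
\end{equation}
Hence $\int\sa^{\iota-1}|w|^2dy\les\|w\|_V^2$. Together with Rellich's theorem, this shows that $V$ is compactly embedded in $L^2(\sa^\iota)$ and in $L^2(\mu)$. Multiplying by $1-\chi(\sa/s)$ and mollifying shows that smooth tangent fields vanishing near $\Gamma$ are dense in $V$. Smooth functions are also dense in $H^1(\sa^\iota)$, by inward translation and mollification in the charts of Section \ref{sec-ell}.

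\medskip
\noindent{\bf The interpolation inequality.} For small $\varrho$, each set $\Oa\cap B_\varrho(y)$ with $y\in\bar\Oa$ contains a ball of radius comparable to $\varrho$ on which $\sa\gtrsim\varrho$. Comparing a function $f$ with its first order Taylor polynomial on that ball, we obtain
\begin{align*}
\|f\|_{C^\al}&\les\varrho\|f\|_{C^{1,\al}}+\varrho^{-\al-(n+\iota)/2}\|f\|_{L^2(\sa^\iota)},\\
\|\na f\|_{C^0}&\les\varrho^\al\|f\|_{C^{1,\al}}+\varrho^{-1-(n+\iota)/2}\|f\|_{L^2(\sa^\iota)} .
\end{align*}
Both inequalities hold for Hilbert-valued $f$. The second one, with values in $H^k$, bounds $[\na z]_{k,0}$ as in \eqref{interp}.

Next, let $z_j$ be the part of $z$ with frequencies $2^j\le(1+\la^2+\tau^2)^{1/2}<2^{j+1}$, where $j\ge0$. The first inequality, with values in $H^0$ and $\varrho=\epsilon8^{-j}$, gives
\[
[z_j]_{k+2,\al}\les\epsilon2^{-j}\cS(z)+C_\epsilon2^{(k+2+3\al+3(n+\iota)/2-K)j}\|z\|_K .
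\]
Since $K-k\ge2(n+\iota)+6$, we can sum over $j$. This proves \eqref{interp}.

\medskip
\noindent{\bf The basic identity.}

\begin{lem}\label{lem-basic}
For a stationary configuration and $w\in V$,
\begin{equation}\label{identity}
B(w,w)=\iota\int\sa^{\iota-1}(\ka\sa\dv w+w\cdot\na\sa)^2dy+\frac12\int P|\curl w|^2dy .
\end{equation}
If $\Oa$ is simply connected, then $B$ is coercive on $V$.
\end{lem}

{\em Proof.} By density we may assume that $w$ is smooth. Differentiating \eqref{chart} twice gives $N\cdot Q(w,w)=-\na^2d(w,w)$ on $W$. Since $\na\Phi=-\na\sa$, the terms of \eqref{B} containing $Q$ add up to $\int_WP\,\na^2d(w,w)$.

Apply the divergence theorem to the field
\[
P\big((w\cdot\na)w-w\dv w\big)-\sa^\iota(w\cdot\na\sa)w ,
\]
whose normal component on $W$ is $-P\,\na^2d(w,w)$. This gives
\begin{align*}
&\int\big(P\,\na w:(\na w)^T-\sa^\iota\na^2\sa(w,w)\big)dy+\int_WP\,\na^2d(w,w)\\
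&\qquad=\int\big(P(\dv w)^2+2\sa^\iota(w\cdot\na\sa)\dv w+\iota\sa^{\iota-1}(w\cdot\na\sa)^2\big)dy .
\end{align*}
Now \eqref{identity} follows from $|\na w|^2=\na w:(\na w)^T+\frac12|\curl w|^2$ and $(1+\ka)P=\ka\sa^{\iota+1}$.

By \eqref{B}, $\|w\|_V^2\les B(w,w)+C(w,w)$. In view of the compact embedding, it remains to show that $B(w,w)=0$ implies $w=0$. In that case \eqref{identity} gives $w=\na q$ and $\dv(\sa^\iota w)=0$. Test the last equation with $(1-\chi(\sa/s))q$. The term containing $\chi'$ tends to zero as $s\to0$, because $q$ and $w$ belong to $L^2(\sa^{\iota-1})$ by \eqref{hardy}. Hence $(w,w)=0$. \hfill$\Box$

\end{document}
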